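\documentclass[3p,times]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lema}{Lemma}
\newtheorem{Cor}[lema]{Corollary}
\newtheorem{definition}[lema]{Definition}
\newtheorem{Rem}[lema]{Remark}
\newtheorem{convention}[lema]{Convention}

\newcommand{\ku}{\Bbbk}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathfrak D}
\newcommand{\BV}{\mathfrak B}
\newcommand{\Sn}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oC}{\overline{\cC}}
\newcommand{\fL}{\mathsf L}
\newcommand{\fM}{\mathsf M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\sVec}{sVec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
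\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{frontmatter}
\title{Fusion categories for quantum groups at non-abelian groups\\ and for all finite braided tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC$ be the category of modules over a quantum group at a non-abelian group or, more generally, any finite braided tensor category in characteristic zero. The quotient of $\cC$ by the negligible morphisms usually has infinitely many simple objects. We prove that it is always finite over its M\"uger center: two non-negligible indecomposable objects of the same block differ by a transparent object. This attaches to $\cC$ a slightly degenerate braided fusion category, without any use of tilting modules. We deduce a Verlinde formula for blocks, and we show that the Reshetikhin--Turaev link invariants of a finite ribbon category are those of a ribbon fusion category. As an example, the quotient for the double of the 12-dimensional Fomin--Kirillov algebra is the representation category of a supergroup.
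\end{abstract}
\end{frontmatter}

\section{Introduction}

A central reason to study modules over quantum groups at roots of unity is that they produce fusion categories, and hence invariants of links and $3$-manifolds. The problem of obtaining fusion categories from other non-semisimple Hopf algebras, by discarding the modules of quantum dimension zero, was put forward by Andruskiewitsch, Angiono, Garc\'ia Iglesias, Torrecillas and Vay \cite{AAGTV}. The aim of this paper is to solve it for all finite-dimensional quasitriangular Hopf algebras.

Our motivating case is the following. Let $G$ be a finite group and $V$ a Yetter--Drinfeld module over $\ku G$ with finite-dimensional Nichols algebra $\BV(V)$, where $\ku$ is algebraically closed of characteristic zero. Let $\D$ be the Drinfeld double of $\BV(V)\#\ku G$. For non-abelian $G$, Pogorelsky and Vay \cite{PV1} called $\D$ a \emph{quantum group at a non-abelian group} and classified its simple modules by highest weights. To explain what is missing in this setting, we recall the classical one.

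Let $U$ be Lusztig's quantum group at a root of unity of large enough order. Then, see \cite{And,AP,BK},
\begin{enumerate}
\item[(a)] the tilting $U$-modules are closed under tensor products and direct summands;
\item[(b)] only finitely many indecomposable tilting modules have non-zero quantum dimension, so that discarding the others leaves a braided fusion category;
\item[(c)] its simple objects correspond to the regular linkage classes, and its fusion rules are given by a Verlinde formula.
\end{enumerate}

For $\D$, the modules with both a standard and a costandard filtration are the projective ones \cite{BT,Vay}. They all have quantum dimension zero if $V\neq0$, so the recipe in (b) leaves nothing. One may instead divide the whole category $\cC$ of $\D$-modules by the negligible morphisms. The resulting \emph{semisimplification} $\oC$ is semisimple \cite{BW,AK,EO}, but its simple objects are all the non-negligible indecomposable modules, and $\D$ is wild already in the smallest non-abelian example \cite{PV2}.

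We show that (b) and (c) survive in $\oC$, for \emph{every} finite braided tensor category $\cC$. Let $\cE$ be the M\"uger center of $\oC$, formed by the objects whose double braiding with every object is trivial. By a theorem of Deligne, $\cE$ is the representation category of an affine supergroup scheme. Our main result, Theorem \ref{thm:blocks}, is that
\begin{quote}
\emph{if $X$ and $Y$ are non-negligible indecomposable objects in the same block of $\cC$, then $Y$ is a direct summand of $X\ot T$ in $\oC$ for some $T\in\cE$.}
\end{quote}
Thus $\oC$ is a finite extension of a supergroup category. Dividing out by the supergroup, we obtain braided monoidal functors
$$
\cC\longrightarrow\oC\longrightarrow\cM(\cC),
$$
where $\cM(\cC)$ is a braided \emph{fusion} category with M\"uger center $\sVec$, Theorem \ref{thm:fusion}. It contains every non-degenerate fusion subcategory of $\oC$, that is, every non-degenerate category that the procedure of \cite{AAGTV} can extract from $\cC$.

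If $\cC$ is ribbon, then its Reshetikhin--Turaev link invariants are those of a ribbon fusion category, Corollary \ref{cor:links}, and its blocks obey a Verlinde formula, Theorem \ref{thm:verlinde}. For $\D$, the matrix in this formula is read from the weights of the simple modules, Theorem \ref{thm:D}. These are the data computed in \cite{PV1} and, recently, for the tetrahedron in \cite{FGI}.

Semisimplifications were studied systematically by Etingof and Ostrik \cite{EO}, who computed them in several cases, including some attached to quantum $\mathfrak{sl}_2$. For $U$, a linkage principle for tensor products governed by the Verlinde rules is due to Gruber \cite{Gr}. The passage from a braided \emph{fusion} category to its quotient by the M\"uger center is due to Brugui\`eres and M\"uger \cite{Br,Mu}, see also \cite{DGNO}. We know of no earlier finiteness theorem for the semisimplification of an arbitrary finite braided tensor category.

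The idea of the proof is the following. The forgetful functor $\cZ(\cC)\to\cC$ from the Drinfeld center has a left adjoint, because $\cC$ is finite. The quotient functor $\cC\to\oC$ is not exact, but it is full and monoidal, and so it carries this finiteness to $\cZ(\oC)$. This gives a projective object in a suitable subcategory of $\cZ(\oC)$, which replaces the Kirby color of the finite theory.

\subsection{A quantum group at the symmetric group $\Sn_3$}

Let $\D$ be the double attached to the 12-dimensional Fomin--Kirillov algebra. Combining our results with the composition series found in \cite{PV1}, we prove in Theorem \ref{thm:S3} that
\begin{itemize}
\item the semisimplification of the category of all $\D$-modules is symmetric, hence it is the representation category of a supergroup;
\item the associated fusion category is $\sVec$;
\item the invariant of a link colored by arbitrary $\D$-modules is the product of their quantum dimensions.
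\end{itemize}
No knowledge of the indecomposable modules is needed. We do not determine the supergroup.

\section{Preliminaries}

The field $\ku$ is algebraically closed of characteristic zero. We follow the terminology of \cite{EGNO}. In particular, a tensor category is $\ku$-linear, abelian and rigid, with $\End(\one)=\ku$, finite-dimensional Hom spaces and objects of finite length. The length of $X$ is denoted by $\ell(X)$. We write $\sVec$ for the category of finite-dimensional super vector spaces and $\Pi$ for its odd line.

Let $c$ be a braiding. An object $X$ is \emph{transparent} if $c_{U,X}c_{X,U}=\id$ for all $U$. The transparent objects form the \emph{M\"uger center}. A braided fusion category is \emph{non-degenerate} if its M\"uger center is trivial, and \emph{slightly degenerate} if it is $\sVec$.

\subsection{}\label{sub:traces}
Let $\ev_X:X^*\ot X\to\one$ and $\coev_X:\one\to X\ot X^*$ be the duality morphisms. For $a:X\to X^{**}$ we set $\Tr(a)=\ev_{X^*}(a\ot\id)\coev_X$. Then
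\begin{align}\label{eq:Tr}
\Tr(a\ot b)=\Tr(a)\Tr(b)\quad\mbox{and}\quad\Tr(af)=\Tr(f^{**}a)\quad\mbox{for }f\in\End(X).
\end{align}
In a tensor category, $\Tr$ is additive on short exact sequences \cite[\S4.7]{EGNO}. A rigid braided category has the Drinfeld natural isomorphism $u_X:X\to X^{**}$. We put $\tr(f)=\Tr(u_Xf)$ for $f\in\End(X)$.

Let $\cC$ be a braided tensor category. A morphism $f:X\to Y$ is \emph{negligible} if $b(f\ot\id_Z)a=0$ for all $Z$, $a:\one\to X\ot Z$ and $b:Y\ot Z\to\one$. By rigidity, this means that $\tr(gf)=0$ for all $g:Y\to X$. Negligible morphisms form an ideal which is stable under tensoring on the right, hence on both sides by the braiding. The quotient $\oC$ has the same objects as $\cC$, and it is rigid and braided. An object is negligible if its identity is. We recall the following standard fact, cf. \cite{BW,AK,EO}.

\begin{lema}\label{le:ss}
$\oC$ is a semisimple tensor category. Its simple objects are the indecomposable $X\in\cC$ with $\tr(\id_X)\neq0$. If $X$ is one of them, then some composition factor of $X$ in $\cC$ is not negligible.
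\end{lema}

\begin{proof}
If $f\in\End(X)$ is nilpotent, then $\tr(f)=0$, by additivity along the filtration by the kernels of the powers of $f$. Hence every non-invertible morphism between indecomposable objects is negligible. The first two claims follow from the Krull--Schmidt theorem, and the last one from additivity.
\end{proof}

If $\cC$ has a pivotal structure with dimension $d$, then an indecomposable $X$ is negligible if and only if $d(X)=0$.

\subsection{}\label{sub:center}
The Drinfeld center $\cZ(\cC)$ is a braided tensor category. Its objects are pairs formed by $W\in\cC$ and a half-braiding $U\ot W\to W\ot U$. The forgetful functor $\Phi:\cZ(\cC)\to\cC$ is exact, faithful and monoidal. There are two monoidal functors $\cC\to\cZ(\cC)$,
$$
X\longmapsto X_+=(X,c_{-,X})\quad\mbox{and}\quad X\longmapsto X_-=(X,c_{X,-}^{-1}).
$$
A morphism $f:X\to Y$ is a morphism $X_+\to Y_-$ if and only if $(c_{Y,U}c_{U,Y}-\id)(\id_U\ot f)=0$ for all $U$. That is,
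\begin{align}\label{eq:pm}
\Hom_{\cZ(\cC)}(X_+,Y_-)=\{f:X\to Y\mid\mbox{the image of $f$ is transparent}\}.
\end{align}

If $\cC$ is finite, then so is $\cZ(\cC)$, and $\Phi$ has a left adjoint \cite[\S1.8, \S7.13]{EGNO}. Hence there are $I\in\cZ(\cC)$ and $\eta:\one\to\Phi I$ such that
\begin{align}\label{eq:I}
\Hom_{\cZ(\cC)}(I,W)\longrightarrow\Hom_\cC(\one,\Phi W),\quad\varphi\longmapsto\varphi\eta,
\end{align}
is bijective for all $W\in\cZ(\cC)$.

\subsection{}\label{sub:deligne}
We will use \emph{Deligne's theorem} \cite{De}. Let $\cE$ be a symmetric tensor category over $\ku$ in which $\ell(X^{\ot n})$ grows at most exponentially for each $X$. Then there is a symmetric tensor functor $\omega:\cE\to\sVec$, and $\cE\simeq\Rep(\Gamma,z)$. Here $\Gamma$ is an affine supergroup scheme, and one takes the representations on which the element $z\in\Gamma$ acts by the parity. No finite generation is required, see \cite[\S6.4]{Co} and \cite{CEO}.

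\subsection{}\label{sub:ribbon}
Consider a semisimple ribbon category. Let $X$ be simple and $U$ arbitrary. The partial trace over $U$ of the double braiding on $X\ot U$ is a scalar $\chi_X(U)$. The map $\chi_X$ is a character of the Grothendieck ring, and
\begin{align}\label{eq:sym}
d(X)\chi_X(U)=d(U)\chi_U(X)\quad\mbox{if $U$ is simple too}.
\end{align}
If a simple object $Y$ is a summand of $X\ot T$ with $T$ transparent, then $\chi_X=\chi_Y$. In a ribbon \emph{fusion} category the converse holds \cite[Theorem 3.4]{DGNO}.

\section{The semisimplification of a finite braided tensor category}

In this section $\cC$ is a finite braided tensor category, $\cS=\oC$, and $\cE$ is the M\"uger center of $\cS$. For $Z\in\cS$, we denote by $Z^{\rm tr}$ its largest transparent summand.

\begin{definition}
Two simple objects $X,Y\in\cS$ are \emph{linked} if $Y$ is a summand of $X\ot T$ for some $T\in\cE$. Equivalently, $(X^*\ot Y)^{\rm tr}\neq0$. This is an equivalence relation, whose classes are the \emph{components} of $\cS$.
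\end{definition}

\subsection{A semisimple subcategory of the center}

Let $\cT$ be the full subcategory of $\cZ(\cS)$ formed by the subquotients of the objects $X_+\ot Y_-$ with $X,Y\in\cS$. It is closed under direct sums, duals and tensor products, the last because $\cZ(\cS)$ is braided and $\ot$ is exact. Thus $\cT$ is a tensor category. We will prove that it is semisimple.

\begin{lema}\label{le:hom}
Let $X,Y,X',Y'\in\cS$.
\begin{enumerate}
\item[(i)] If $\Hom_\cT(X_+\ot Y_-,X'_+\ot Y'_-)\neq0$, then $(X'^*\ot X)^{\rm tr}\neq0$.
\item[(ii)] Every non-zero morphism $\varphi:X_+\ot Y_-\to\one$ in $\cT$ has a section.
\end{enumerate}
\end{lema}

\begin{proof}
(i) By rigidity there is a non-zero morphism $(X'^*\ot X)_+\to(Y'\ot Y^*)_-$. Its image is transparent by \eqref{eq:pm}, and it is a summand of $X'^*\ot X$ because $\cS$ is semisimple.

(ii) Restricting to a summand on which $\varphi$ is non-zero, we may assume that $X$ and $Y$ are simple. Then $\varphi$ gives an isomorphism $X_+\to(Y^*)_-$, so $Y$ is transparent by \eqref{eq:pm}. Hence $X_+\ot Y_-=(X\ot Y)_+$. Any section of $\varphi$ in $\cS$ is then a morphism $\one_+\to(X\ot Y)_+$.
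\end{proof}

The quotient functor $\cC\to\cS$ is monoidal, full and the identity on objects. Hence it takes half-braidings to half-braidings and induces a functor $\cZ(\cC)\to\cZ(\cS)$, which preserves the objects $X_+\ot Y_-$. We denote by $\overline I\in\cZ(\cS)$ the image of the object $I$ of \eqref{eq:I}. We do not claim that $\overline I$ belongs to $\cT$.

Let $W\in\cT$ and $a\in\Hom_\cS(\one,\Phi W)$. We write $\langle a\rangle$ for the smallest subobject of $W$ through whose underlying object $a$ factors. The pair $(W,a)$ is \emph{cyclic} if $W=\langle a\rangle$.

\begin{lema}\label{le:bound}
If $(W,a)$ is cyclic, then $\ell(\Phi W)\leq\ell(\Phi\overline I)$, the lengths being taken in $\cS$.
\end{lema}

\begin{proof}
Write $W=W_1/W_2$ with $W_1\subseteq X_+\ot Y_-$. As $\cS$ is semisimple, $a$ lifts to $a_1:\one\to\Phi W_1$, and $W$ is a quotient of $\langle a_1\rangle$. We view $a_1$ as a morphism $\one\to X\ot Y$ and lift it to $\cC$. By \eqref{eq:I}, the lift equals $\varphi\eta$ for some $\varphi:I\to X_+\ot Y_-$ in $\cZ(\cC)$. The image of the induced morphism $\overline I\to X_+\ot Y_-$ in $\cZ(\cS)$ therefore contains $\langle a_1\rangle$.
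\end{proof}

\begin{lema}\label{le:T}
The category $\cT$ is semisimple.
\end{lema}

\begin{proof}
By Lemma \ref{le:bound}, there is a cyclic pair $(P,p)$ with $\ell(\Phi P)$ maximal. Let $W\in\cT$ and $a:\one\to\Phi W$. The subobject $Q=\langle(p,a)\rangle$ of $P\oplus W$ is cyclic and projects onto $P$. By maximality, $Q\to P$ is an isomorphism. Hence there is a morphism $P\to W$ taking $p$ to $a$, and it is unique because $P=\langle p\rangle$. Thus
$$
\Hom_\cT(P,-)\simeq\Hom_\cS(\one,\Phi(-)).
$$
The right-hand side is exact, so $P$ is projective in $\cT$.

A projective object of a tensor category is also injective \cite[Proposition 6.1.3]{EGNO}. Indeed, $P\ot-$ takes short exact sequences to split ones, so $\Hom(P^*,-)\simeq\Hom(\one,P\ot-)$ is exact. Hence $P^*$ is projective, and $P$ is injective by duality. Being projective and injective, $P$ is a direct summand of any object $X_+\ot Y_-$ of which it is a subquotient.

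Let $\varepsilon:P\to\one$ be the morphism taking $p$ to $\id_\one$. Its composite with the projection $X_+\ot Y_-\to P$ is non-zero, so it has a section by Lemma \ref{le:hom} (ii). Then $\varepsilon$ has a section and $\one$ is projective. Therefore every $W\simeq\one\ot W$ is projective in $\cT$.
\end{proof}

\subsection{Blocks and components}

\begin{thm}\label{thm:blocks}
Two non-negligible indecomposable objects in the same block of $\cC$ are linked in $\oC$. In particular, every component of $\oC$ contains a simple object of $\cC$, and there are only finitely many components.
\end{thm}

\begin{proof}
For $U\in\cC$ set $W_U=U_+\ot(U^*)_-$. By \eqref{eq:I}, there is a unique $\varphi_U:I\to W_U$ in $\cZ(\cC)$ with $\varphi_U\eta=\coev_U$.

Let $X$ and $Y$ be non-negligible indecomposable objects which are not linked. By Lemmas \ref{le:hom} (i) and \ref{le:T}, $W_X$ and $W_Y$ are semisimple objects of $\cT$ with no common simple summand. Hence every subobject of $W_X\oplus W_Y$ is the direct sum of its two projections. We apply this to the image $J$ of
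$$
(\varphi_X,\varphi_Y):\overline I\longrightarrow W_X\oplus W_Y.
$$
The morphism $(\coev_X,\coev_Y)$ factors through $\Phi J$, and therefore so does $(\coev_X,0)$. The epimorphism $\Phi\overline I\to\Phi J$ splits in $\cS$. So there is a morphism $v:\one\to\Phi I$ in $\cC$ such that
\begin{align}\label{eq:v}
\varphi_Xv=\coev_X\quad\mbox{and}\quad\varphi_Yv=0\quad\mbox{in }\cS.
\end{align}

For each $U\in\cC$, define $\zeta_U\in\End_\cC(U)$ by $(\zeta_U\ot\id)\coev_U=\varphi_Uv$. We claim that $\zeta$ is natural. If $h:U\to U'$, then $(h\ot\id)\varphi_U$ and $(\id\ot h^*)\varphi_{U'}$ are morphisms $I\to U'_+\ot(U^*)_-$ in $\cZ(\cC)$. They agree on $\eta$, so they are equal by \eqref{eq:I}. Composing with $v$, we obtain $h\zeta_U=\zeta_{U'}h$.

The center of a block is a local algebra. Hence, on each block, $\zeta$ is a fixed scalar plus a nilpotent transformation. By \eqref{eq:v}, this scalar is $1$ on the block of $X$ and $0$ on the block of $Y$. So the two blocks are different. The last claim follows from Lemma \ref{le:ss}.
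\end{proof}

\begin{Rem}
Up to this point, the proofs are valid over an algebraically closed field of any characteristic.
\end{Rem}

\subsection{The fusion category}\label{sub:fusion}

We now divide $\cS$ by its M\"uger center. In \S\ref{sub:verlinde} we need a slight variant, so we work with a subcategory.

\begin{convention}\label{conv}
We fix a tensor subcategory $\cE_0\subseteq\cE$ and finitely many objects $X_i\in\cS$ such that every simple object of $\cS$ is a summand of some $X_i\ot T$ with $T\in\cE_0$. By Theorem \ref{thm:blocks}, we can take $\cE_0=\cE$.
\end{convention}

The length of $X^{\ot n}$ in $\cS$ is at most its length in $\cC$, which is at most $\operatorname{FPdim}(X)^n$. By \S\ref{sub:deligne}, we can fix a symmetric tensor functor $\omega:\cE_0\to\sVec$. A superscript $s$ will denote the product with $\sVec$; thus $\cS^s=\cS\boxtimes\sVec$. We extend $\omega$ to $\cE_0^s$ by $\omega(\Pi)=\Pi$.

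Let $\omega_*$ be the right adjoint of $\omega$ on ind-objects and put $A=\omega_*(\one)$. It is a commutative algebra in the ind-completion of $\cE_0^s$, and $\Hom(T,A)=\Hom(\omega T,\one)$. The projection formula gives isomorphisms of $A$-modules
\begin{align}\label{eq:proj}
T\ot A\simeq\omega_*(\omega T)\simeq\omega(T)\ot A\quad\mbox{for }T\in\cE_0^s.
\end{align}

Let $\cM_0$ be the category of direct summands of the free $A$-modules $FX=X\ot A$ with $X\in\cS^s$. Since $A$ is commutative and transparent, $\cM_0$ is a rigid braided monoidal category under $\ot_A$, and $F$ is a braided monoidal functor. If $Z^0$ denotes the largest summand of $Z$ in $\cE_0^s$, then
\begin{align}\label{eq:homM}
\Hom_{\cM_0}(FX,FY)=\Hom(Y^*\ot X,A)=\Hom_{\sVec}\bigl(\omega((Y^*\ot X)^0),\one\bigr).
\end{align}
In particular, these spaces are finite-dimensional, $\End(\one)=\ku$, and $\one$ and $F\Pi$ span a copy of $\sVec$ in $\cM_0$.

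Semisimplicity of $\cM_0$ needs an argument, because a supergroup need not preserve the radical of an algebra on which it acts. We borrow the counting of permutation braids from Etingof and Penneys \cite{EP}.

\begin{lema}\label{le:M}
$\cM_0$ is a braided fusion category. Its transparent objects are the direct summands of the objects $FT$ with $T\in\cE^s$.
\end{lema}

\begin{proof}
The Krull--Schmidt theorem holds in $\cM_0$. By Convention \ref{conv} and \eqref{eq:proj}, every indecomposable object is a summand of some $FX_i$ or $F(\Pi\ot X_i)$. Hence there are finitely many indecomposable objects. It follows that $\dim\End(Y^{\ot n})$ grows at most exponentially for each $Y\in\cM_0$.

We next observe that every non-zero morphism $\one\to FZ$ has a retraction. Indeed, write $Z=Z^0\oplus Z'$. Then $\Hom(\one,FZ')=0$ by \eqref{eq:homM}, and $FZ^0\in\sVec$ by \eqref{eq:proj}. By rigidity, we deduce that
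\begin{align}\label{eq:nondeg}
\mbox{for each non-zero $f:Y\to Y'$ in $\cM_0$ there is $g:Y'\to Y$ with $\tr(gf)\neq0$.}
\end{align}

Let $Y$ be indecomposable and suppose that $\End(Y)\neq\ku$. Applying \eqref{eq:nondeg} to an element in the last non-zero power of the radical, we find $x\in\End(Y)$ with $x^2=0$ and $\tr(x)\neq0$. Let $x_i\in\End(Y^{\ot n})$ act by $x$ on the $i$-th factor, and set
$$
t(f)=\Tr\bigl(u_Y^{\ot n}\,f\,x_1\cdots x_n\bigr),\quad f\in\End(Y^{\ot n}).
$$
Then $t(\id)=\tr(x)^n\neq0$. Let $\beta$ be a braid with non-trivial underlying permutation. There are $i\neq j$ with $\beta x_i=x_j\beta$. Put $y=\prod_{k\neq i}x_k$, so that $yx_j=0$. By naturality of $u$ and \eqref{eq:Tr},
$$
t(\beta)=\Tr\bigl(u_Y^{\ot n}x_j\beta y\bigr)=\Tr\bigl(x_j^{**}u_Y^{\ot n}\beta y\bigr)=\Tr\bigl(u_Y^{\ot n}\beta yx_j\bigr)=0.
$$
Choose a braid $\beta_\sigma$ over each $\sigma\in\Sn_n$. The matrix $\bigl(t(\beta_\tau^{-1}\beta_\sigma)\bigr)$ is diagonal and invertible. Hence $\dim\End(Y^{\ot n})\geq n!$ for all $n$, a contradiction.

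Thus $\End(Y)=\ku$ for all indecomposable $Y$. If $Y'\not\simeq Y$ is indecomposable, then every composite $Y\to Y'\to Y$ is non-invertible, hence zero. So $\Hom(Y,Y')=0$ by \eqref{eq:nondeg}. This proves that $\cM_0$ is a fusion category.

Clearly $FT$ is transparent for $T\in\cE^s$. Conversely, let $Y$ be a transparent simple summand of $FX$, with $X\in\cS^s$ simple. For $U\in\cS^s$, the double braiding of $FU$ with $Y$ is the double braiding of $U$ with the ind-object underlying $Y$. Hence any simple subobject $T'$ of this ind-object lies in $\cE^s$. Since $T'\subseteq X\ot T$ for some simple $T\subseteq A$, the object $X$ is a summand of $T'\ot T^*$. So $X\in\cE^s$.
\end{proof}

\begin{definition}
We write $\cM(\cC)$ for the category $\cM_0$ obtained from $\cE_0=\cE$.
\end{definition}

\begin{thm}\label{thm:fusion}
Let $\cC$ be a finite braided tensor category. Then $\cM(\cC)$ is a slightly degenerate braided fusion category, and $F:\oC\to\cM(\cC)$ is a braided tensor functor with the following properties.
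\begin{enumerate}
\item[(i)] Every simple object of $\cM(\cC)$ is a summand of $FX\oplus(\Pi\ot FX)$ for some simple object $X$ of $\cC$.
\item[(ii)] Simple objects $X,Y\in\oC$ are linked if and only if $FX$ and $FY\oplus(\Pi\ot FY)$ have a common summand. In particular, $X$ is transparent if and only if $FX\in\sVec$.
\item[(iii)] $F$ is fully faithful on every non-degenerate fusion subcategory $\cF$ of $\oC$.
\end{enumerate}
\end{thm}

\begin{proof}
The first claim follows from Lemma \ref{le:M} and \eqref{eq:proj}. Item (i) follows from Theorem \ref{thm:blocks} and \eqref{eq:proj}. Item (ii) follows from \eqref{eq:homM}, since $\omega$ is faithful.

For (iii), let $X,Y\in\cF$. Then $(Y^*\ot X)^{\rm tr}$ is a transparent object of $\cF$, hence a sum of copies of $\one$. So \eqref{eq:homM} reduces to $\Hom(Y^*\ot X,\one)=\Hom(X,Y)$.
\end{proof}

When a tilting theory is available, it determines the whole semisimplification up to the supergroup.

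\begin{Cor}\label{cor:split}
Let $\cF\subseteq\oC$ be a non-degenerate fusion subcategory. Assume that each block of $\cC$ with a non-negligible object contains a simple object of $\cF$. Then
$$
\oC\simeq\cF\boxtimes\Rep(\Gamma,z)\quad\mbox{and}\quad\cM(\cC)\simeq\cF\boxtimes\sVec
$$
as braided categories, where $\cE\simeq\Rep(\Gamma,z)$.
\end{Cor}

\begin{proof}
The tensor product gives a braided functor $\cF\boxtimes\cE\to\oC$. For $X,X'\in\cF$, the object $(X'^*\ot X)^{\rm tr}$ is a sum of copies of $\one$. Hence, for $T,T'\in\cE$,
$$
\Hom(X\ot T,X'\ot T')=\Hom(X'^*\ot X,T'\ot T^*)=\Hom(X,X')\ot\Hom(T,T').
$$
So the functor is fully faithful. It reaches every simple object by Theorem \ref{thm:blocks}. The second equivalence follows from the first, \eqref{eq:proj} and \eqref{eq:homM}.
\end{proof}

For instance, let $\cC$ be the category of modules over $u_q(\mathfrak{sl}_2)$, with $q$ of odd order $N>1$. The simple modules of dimensions $i$ and $N-i$ share a block, and the one of dimension $N$ is projective. The corollary applies to the Verlinde category spanned by the simple modules of odd dimension less than $N$.

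\subsection{Link invariants and the Verlinde formula}\label{sub:verlinde}

Assume now that $\cC$ is ribbon, with twist $\theta$. Then so is $\cS$. On $\cE$ the twist is multiplicative and invariant under duality, so it acts on simple objects by $\pm1$. Let $\cE^+\subseteq\cE$ be the tensor subcategory where $\theta=\id$. If $T,T'\in\cE$ are simple with twist $-1$, then $T'$ is a summand of $T\ot(T^*\ot T')$, and $T^*\ot T'\in\cE^+$. So $\cE_0=\cE^+$ satisfies Convention \ref{conv}.

Let $\cM^+(\cC)$ be the corresponding fusion category; it is $\cM(\cC)$ if $\cE^+=\cE$. We give $\sVec$ the trivial twist. Then $\theta_A=\id$, so $\theta_X\ot\id_A=\theta_{X\ot A}$ is natural for all morphisms of free modules. Thus $\cM^+(\cC)$ is ribbon and $F$ is a ribbon functor. Ribbon functors preserve link invariants, and we obtain the following.

\begin{Cor}\label{cor:links}
Let $\cC$ be a finite ribbon category. The Reshetikhin--Turaev invariant of a framed link colored by objects $U_1,\dots,U_m$ of $\cC$ equals the invariant of the same link colored by $FU_1,\dots,FU_m$ in the ribbon fusion category $\cM^+(\cC)$. \qed
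\end{Cor}

Let $L_1,\dots,L_r$ be representatives of the components of $\cS$, and set
$$
s_{ij}=\chi_{L_i}(L_j)/d(L_j).
$$
By \S\ref{sub:ribbon}, the matrix $s$ is symmetric and does not depend on the representatives. By Theorem \ref{thm:blocks}, these can be chosen among the simple objects of $\cC$.

\begin{thm}\label{thm:verlinde}
Let $\cC$ be a finite ribbon category, and let $X$ and $Y$ be non-negligible indecomposable objects in the components $i$ and $j$, respectively.
\begin{enumerate}
\item[(i)] The matrix $s$ is invertible. Hence $X$ and $Y$ are linked if and only if $\chi_X=\chi_Y$.
\item[(ii)] The dimensions of the indecomposable summands of $X\ot Y$ in the component $k$ add up to
$$
d(X)\,d(Y)\sum_{l=1}^r s_{il}\,s_{jl}\,(s^{-1})_{lk}.
$$
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $a$ and $b$ range over the simple objects of $\cM^+(\cC)$, and put $f_j(a)=\chi_a(FL_j)$. Each $a$ is a summand of $FZ$ or $\Pi\ot FZ$ for some simple $Z\in\cS$. If $Z$ is in the component $m$, then $f_j(a)=\chi_Z(L_j)=s_{mj}\,d(L_j)$. So it suffices to show that the functions $f_1,\dots,f_r$ are linearly independent. By \eqref{eq:sym},
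$$
d(a)f_j(a)=\sum_b[FL_j:b]\,d(b)\,\chi_b(a).
$$
The right-hand side is a linear combination of characters of the Grothendieck ring. Its coefficients add up to $d(L_j)\neq0$. Distinct characters are linearly independent, so it remains to see that no character occurs for two different indices.

Let $b\subseteq FL_j$ and $b'\subseteq FL_l$ with $\chi_b=\chi_{b'}$. By \S\ref{sub:ribbon} and Lemma \ref{le:M}, $b'$ is a summand of $b\ot FT$ for some $T\in\cE^s$. Then $\Hom(FL_l,F(L_j\ot T))\neq0$. By \eqref{eq:homM}, $L_j$ and $L_l$ are linked, that is, $j=l$.

(ii) Let $c_k$ be the sum in question. We evaluate the character $\chi_{L_l}$ at $X\ot Y$. By \eqref{eq:sym}, $\chi_{L_l}(Z)=d(Z)s_{kl}$ for each simple $Z$ in the component $k$. Hence $d(X)d(Y)s_{il}s_{jl}=\sum_kc_ks_{kl}$, and we conclude by (i).
\end{proof}

\section{A quantum group at a non-abelian group}

Let $\D$ be the Drinfeld double of $H=\BV(V)\#\ku G$, with the conventions of \cite{PV1}, and let $\cC$ be its category of finite-dimensional modules. We recall some facts from \cite[Section 3]{PV1}.

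There is a triangular decomposition $\D=\BV(V)\ot\D(G)\ot\BV(\overline V)$, and $\D(G)$ is the coradical of $\D$. The simple $\D(G)$-modules $M(g,\varrho)$ are indexed by the conjugacy classes of elements $g\in G$ and the irreducible representations $\varrho$ of the centralizer $C_g$. The Verma module $\fM(g,\varrho)$ has a simple head $\fL(g,\varrho)$. This module is graded, and its top component is $M(g,\varrho)$, which is killed by $\overline V$. Every simple $\D$-module is of this form. For a $\D$-module $U$ and $h\in G$, we write $U[h]=\delta_hU$.

If $\D$ is ribbon, then its pivotal structure is given by a group-like element $\kappa$ such that the square of the antipode is conjugation by $\kappa$, and $d(U)$ is the trace of $\kappa$ on $U$. The element $\kappa$ lies in $\D(G)$ and is central there.

\begin{thm}\label{thm:D}
\begin{enumerate}
\item[(i)] Every non-negligible indecomposable $\D$-module is a summand of $\fL(g,\varrho)\ot T$ in $\oC$, for some weight $(g,\varrho)$ and some $T\in\cE$. The non-negligible composition factors of a Verma module are linked to each other.
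\item[(ii)] Assume that $\D$ is ribbon and $d(\fL(g,\varrho))\neq0$. Then, for every $\D$-module $U$,
\begin{align}\label{eq:chi}
\chi_{\fL(g,\varrho)}(U)=\frac1{\dim\varrho}\sum_{h\in C_g}\operatorname{trace}\bigl(\varrho(h)\bigr)\operatorname{trace}\bigl(\kappa g\mid U[h]\bigr).
\end{align}
Therefore the components of $\oC$ and the matrix $s$ are determined by the restrictions of the simple $\D$-modules to $\D(G)$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) A Verma module is indecomposable, since its head is simple. Now apply Theorem \ref{thm:blocks}.

(ii) Let $\{e_a\}$ be a homogeneous basis of $H$ containing $G$, with dual basis $\{f^a\}$. The $R$-matrix of $\D$ is $\sum_af^a\ot e_a$. Hence the scalar $\chi_{\fL(g,\varrho)}(U)$ is the action on $\fL(g,\varrho)$ of
$$
\sum_{a,b}\operatorname{trace}\bigl(\kappa f^be_a\mid U\bigr)\,e_bf^a.
$$
We apply this element to a vector $w\in M(g,\varrho)[g]$. The only $f^a$ which does not kill $w$ is $\delta_g$, and then $e_a=g$. The result lies in the top component, so only the $e_b\in G$ contribute. Thus
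$$
\chi_{\fL(g,\varrho)}(U)\,w=\sum_{h\in G}\operatorname{trace}\bigl(\kappa\delta_hg\mid U\bigr)\,hw.
$$
As $g$ maps $U[h]$ to $U[ghg^{-1}]$, the terms with $h\notin C_g$ vanish. Taking the trace over $M(g,\varrho)[g]$ gives \eqref{eq:chi}. The last claim follows from (i) and Theorem \ref{thm:verlinde}.
\end{proof}

\section{The quantum group at $\Sn_3$ attached to the 12-dimensional Fomin--Kirillov algebra}

Now $G=\Sn_3$, $\sigma=(12)$, $\tau=(123)$ and $V=M(\sigma,-)$. We use the notation and the results of \cite[Section 4]{PV1}.

The square of the antipode of $\D$ is $-1$ on $V\oplus\overline V$ and the identity on $\D(\Sn_3)$. Hence it is conjugation by the group-like element $\kappa=\sgn\in\ku^{\Sn_3}$. The top component of $\BV(V)$ is the trivial module $M(e,+)$, so the distinguished group-like elements of $H$ and $H^*$ are trivial. Since $\kappa^2=1$, the criterion of Kauffman and Radford \cite{KR} shows that $\kappa$ defines a ribbon structure on $\D$.

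\begin{thm}\label{thm:S3}
The semisimplification $\oC$ of the category of $\D$-modules is symmetric, with trivial twist. Hence $\oC\simeq\Rep(\Gamma,z)$ for an affine supergroup scheme $\Gamma$, and $\cM(\cC)\simeq\sVec$. The invariant of any framed link colored by $\D$-modules $U_1,\dots,U_m$ is $d(U_1)\cdots d(U_m)$.
\end{thm}

\begin{proof}
By \cite[Theorem 6]{PV1}, four of the eight simple modules are Verma modules. Their dimension $d$ is a multiple of the trace of $\kappa$ on $\BV(V)$, which is $1-3+4-3+1=0$.

The other four are $\fL(e,+)=\one$, $\fL(e,\rho)$, $\fL(\tau,0)$ and $\fL(\sigma,-)$. They are all composition factors of $\fM(\sigma,-)$ by \cite[Theorem 7]{PV1}, so they lie in the block of $\one$. By Lemma \ref{le:ss}, every non-negligible indecomposable module lies in this block. By Theorem \ref{thm:blocks}, it is linked to $\one$, that is, it is transparent in $\oC$.

The twist is unipotent on the block of $\one$, so it is trivial on $\oC$. The remaining claims follow from \S\ref{sub:deligne} and Theorem \ref{thm:fusion}.
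\end{proof}

\begin{Rem}
By \cite{PV1}, the modules $\fL(e,\rho)$ and $\fL(\tau,0)$ restrict to $M(e,\rho)\oplus M(\sigma,+)\oplus M(\tau,0)$, and $\fL(\sigma,-)$ restricts to $M(\sigma,-)^{\oplus2}\oplus M(\tau,1)\oplus M(\tau,2)$. Hence they correspond to irreducible representations of $\Gamma$ of superdimensions $1$, $1$ and $-2$.

These restrictions also give a direct check of \eqref{eq:chi}. The formula yields $\chi_{\fL(\sigma,-)}(\fL(\tau,0))=1$ and $\chi_{\fL(\sigma,-)}(\fL(\sigma,-))=\chi_{\fL(\tau,0)}(\fL(\sigma,-))=-2$. These are the quantum dimensions, as Theorem \ref{thm:S3} requires.
\end{Rem}

\end{document}
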